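\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\actdim}{\operatorname{actdim}}
\newcommand{\obdim}{\operatorname{obdim}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Plugged cells and action dimension]{Plugged cells and the action dimension of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A right-angled Artin group whose defining flag complex is $2$-dimensional and carries a non-zero $2$-cycle mod $3$ is shown not to act properly on a contractible $5$-manifold. It follows that the upper bound of Avramidi, Davis, Okun and Schreve for the action dimension, valid for complexes of every other dimension, fails for $2$-complexes. The obstruction is a triple linking number mod $3$. It is applied to complexes whose cells are punctured and plugged, in analogy with Krushkal's Bing cells. The same method gives a $\Z[1/3]$-acyclic $2$-complex which does not embed in $\R^4$.
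\end{abstract}

\maketitle

\section{Introduction}

Van Kampen's obstruction is the classical tool for deciding whether a $d$-complex embeds in $\R^{2d}$. Bestvina, Kapovich and Kleiner \cite{BKK} transferred it to the boundary at infinity of a group $\Gamma$. They used it to bound from below the {\em action dimension} $\actdim\Gamma$, the least dimension of a contractible manifold on which $\Gamma$ acts properly discontinuously.

A basic test case is the right-angled Artin group $A_L$ of a finite flag complex $L$. Its generators are the vertices of $L$, and adjacent vertices commute. If $\dim L=d$ then $\actdim A_L\leq 2d+2$. Avramidi, Davis, Okun and Schreve \cite{ADOS} proved:
\begin{enumerate}
\item[(a)] if $H_d(L;\Z/2)\neq 0$, then $\actdim A_L=2d+2$;
\item[(b)] if $H_d(L;\Z/2)=0$ and $d\neq 2$, then $\actdim A_L\leq 2d+1$.
\end{enumerate}
The proof of (b) uses the Whitney trick in $S^{2d}$, and it leaves open whether the bound holds for $d=2$. The main result of this paper shows that it does not. In this dimension the action dimension also detects the prime $3$.

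\begin{theorem}\label{main}
Let $L$ be a finite $2$-dimensional flag complex. If $H_2(L;\Z/3)\neq 0$, then $\actdim A_L=6$.
\end{theorem}

For example, let $L$ be any flag triangulation of the Moore space $S^1\cup_3 D^2$. Then $H_2(L;\Z/2)=0$, and yet $A_L$ acts properly on no contractible $5$-manifold.

There is a parallel statement for embeddings. For $d\geq 3$, a finite $d$-complex $K$ with $H_d(K;\Z/2)=0$ embeds in $\R^{2d}$: its van Kampen obstruction is an element of order at most $2$ in a quotient of $H^d(K;\Z)^{\otimes 2}$, a group of odd order.

\begin{theorem}\label{embedding}
There is a finite $2$-complex $K$ with $\widetilde H_*(K;\Z[1/3])=0$ which does not embed topologically in $\R^4$. In fact every continuous map $K\to\R^4$ sends two disjoint simplices to intersecting sets.
\end{theorem}

\subsection{Outline of the construction}

Our plugged cells resemble Krushkal's Bing cells \cite{K}. He punctures a $2$-handle and plugs the puncture with handles attached to a Bing double. The attaching curve is then no longer null-homologous. His strategy is to list the indeterminacy that the plugs introduce in the Magnus expansion, and to find a coefficient which it does not affect. With respect to that coefficient the plugged cell behaves like a disk.

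We use a different plug, the mapping cylinder of a map $S^1\to S^1$ of degree $3$. Plugging enough triangles of a $2$-complex destroys all of its $2$-cycles mod $2$, and the van Kampen obstruction disappears with them. On the other hand, the boundary of a plugged cell is a cube in the fundamental group, and
\[
(1+y)^3\equiv 1+y^3 \pmod 3 .
\]
Thus the plug contributes nothing to the quadratic terms of the mod $3$ Magnus expansion. These terms are Milnor's triple linking numbers \cite{M}, and we will compute them as cup products.

It remains to force some triple linking number to be non-zero. Let $\Sigma_k$ be the join of three sets of $k$ points. We show that whenever a plugged copy of $\Sigma_8$ lies in $S^4$, or at infinity in a contractible $5$-manifold, it contains three disjoint octahedra with non-zero triple linking number mod $3$. This is theorem \ref{intrinsic}. It is proved by a Borsuk--Ulam argument for the group $\Z/3$, and it implies theorem \ref{embedding}.

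A mod $3$ cycle in $L$ gives, for every $k$, a plugged copy of $\Sigma_k$ at infinity of $A_L$. Now the cells are copies of a subcomplex of $L$. They may have handles, which do contribute to the triple linking numbers. However all of the cells are alike, and $k$ is arbitrary. Ramsey's theorem provides a copy of $\Sigma_8$ on which the contribution of the handles is symmetric in two of the octahedra. Since the triple linking number is antisymmetric, it vanishes.

\subsection{Applications and earlier work}

Let $\obdim$ denote the obstructor dimension of \cite{BKK}, the lower bound for $\actdim$ given by van Kampen's obstruction. Let $F_2$ be the free group of rank two.

\begin{corollary}\label{gap}
Let $L$ be a finite flag $2$-complex with $H_2(L;\Z/2)=0$ and $H_2(L;\Z/3)\neq0$. Then $\obdim A_L\leq 5<\actdim A_L$, and
\[
\actdim (A_L\times F_2)\leq 7<\actdim A_L+\actdim F_2 .
\]
\end{corollary}

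Statement (b), with $d=3$, is used in \cite{AOS} to construct closed aspherical $7$-manifolds with mod $p$ homology growth outside the middle dimension. Theorem \ref{main} shows that for $p=3$ the analogous construction in dimension $5$ is impossible. Upper bounds which do apply to certain $2$-complexes are given in \cite{DLS}.

Freedman, Krushkal and Teichner \cite{FKT} showed that van Kampen's obstruction is incomplete in $\R^4$. The closest later work known to us is that of Avramidi and Nguyen Phan \cite{AN}, who found further complexes with vanishing obstruction and no PL embedding, and that of Arone and Krushkal \cite{AK}, who defined an obstruction using configurations of three points. The failure of PL embeddability can block the proof of (b), but it does not by itself bound the action dimension from below. The $3$-torsion in theorem \ref{embedding} cannot be omitted, since acyclic $2$-complexes embed topologically in $\R^4$ \cite{Kr}.

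Several ingredients of our proof come from elsewhere. Triple linking numbers of surfaces are studied in \cite{CKSS}. The equivariant cohomology of configuration spaces was applied to Borsuk--Ulam theorems in \cite{CL}. The complexes of section \ref{artin model} lie in the extension complex of Kim and Koberda \cite{KK}. The combination of Ramsey's theorem with chain maps that preserve disjointness follows \cite{GPPTW}. A Tverberg-type conjecture on higher linking of spatial graphs, similar in spirit to theorem \ref{intrinsic}, appears in \cite{AKS}.

\subsection{Outline of the paper}

Section \ref{background} collects facts about configuration spaces and deleted joins. Plugged cells are formalized in section \ref{models}. Section \ref{cones} introduces cones in contractible $5$-manifolds and their triple linking numbers. Section \ref{invariant} shows that these numbers cannot all vanish, and the results stated above are deduced in section \ref{proofs}.

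\section{Configurations of three points}\label{background}

Unless stated otherwise, chains and cohomology have coefficients in $\F=\Z/3$. The letter $W$ denotes a contractible topological $5$-manifold without boundary.

Let $G$ be the cyclic group of order $3$, and let $t$ generate $H^2(BG)$. Then $t^4$ generates $H^8(BG)$. A free $G$-space $X$ carries the pulled back class $t^4\in H^8(X/G)$ and the transfer $\tr\colon H^*(X)\to H^*(X/G)$.

Suppose $X$ is a free $G$-CW complex. An invariant cellular $8$-cycle has the form $Z=c+gc+g^2c$, and $c$ projects to a cycle $Z/G$ of $X/G$. Set
\[
\ind Z=\langle t^4,Z/G\rangle .
\]
The index may be computed from any equivariant, augmentation preserving chain map to a free resolution of $\F$ over $\F[G]$, and such a map is unique up to chain homotopy. Hence equivariant, augmentation preserving chain maps preserve the index. Note also that $\langle\tr\theta,Z/G\rangle=\langle\theta,Z\rangle$ for $\theta\in H^8(X)$.

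\subsection{Three points in $W$}

Forgetting points gives fiber bundles of ordered configuration spaces, $\Conf_3W\to\Conf_2W\to W$. Their fibers have the cohomology of $S^4\vee S^4$ and of $S^4$ respectively. In particular $\Conf_2W$ has the cohomology of $S^4$. Fix a generator $\omega\in H^4(\Conf_2W)$, and let $\omega_{ij}\in H^4(\Conf_3W)$ be its pullback by $y\mapsto(y_i,y_j)$. The group $G$ permutes the three points cyclically.

\begin{lemma}\label{transfer}
There is $\epsilon\in\F$ such that $t^4=\epsilon\,\tr(\omega_{12}\,\omega_{13})$ in $H^8(\Conf_3W/G)$.
\end{lemma}

\begin{proof}
Put $X=\Conf_3W$. By the Leray--Hirsch theorem $H^q(X)=0$ for $q>8$, and $H^8(X)$ is spanned by $\omega_{12}\omega_{13}$ and $\omega_{12}\omega_{23}$. Since $\omega_{21}=\pm\omega_{12}$, the second class is, up to sign, a $G$-translate of the first. So it suffices to show that $\tr$ is onto in degree $8$.

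Let $m$ be the largest degree in which the manifold $X/G$ has non-zero cohomology. Every finite $\F[G]$-module $M$ is an iterated extension of trivial modules, so $H^{m+1}(X/G;M)=0$. Therefore the augmentation $\F[G]\to\F$ induces a surjection
\[
H^m(X)=H^m(X/G;\F[G])\longrightarrow H^m(X/G).
\]
This map is the transfer. Hence $m\leq 8$, and $\tr$ is onto in degree $8$.
\end{proof}

\subsection{Deleted joins}

For a simplicial complex $K$, let $J(K)\subset K*K*K$ be the union of the simplices $\sigma_1*\sigma_2*\sigma_3$, where the $\sigma_i$ are pairwise disjoint and some may be empty. The group $G$ acts freely on $J(K)$. Grade augmented chains by the number of vertices. Then $\widetilde C_*(J(K))$ is a subcomplex of $\widetilde C_*(K)^{\otimes3}$.

Let $[k]=\{1,\dots,k\}$ and $\Sigma_k=[k]*[k]*[k]$. A simplex of $\Sigma_k$ is a function $\alpha\colon T\to[k]$ with $T\subset\{1,2,3\}$, oriented by the order of $T$. In particular triangles are points of $[k]^3$. An {\em octahedron} is a $2$-cycle
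\[
S=(b_1-b_1')*(b_2-b_2')*(b_3-b_3'),\qquad b_j\neq b_j'.
\]

\begin{lemma}\label{cycle}
$J(\Sigma_8)$ contains an invariant $8$-cycle $Z$ with $\ind Z\neq0$ which is a linear combination of cycles $S_1*S_2*S_3$, where $S_1,S_2,S_3$ are pairwise disjoint octahedra.
\end{lemma}

\begin{proof}
The complex $J(\Sigma_5)$ is the join of three copies of the $3\times5$ chessboard complex $J([5])$, which is simply connected \cite{BLVZ}. Thus $J(\Sigma_5)$ is $7$-connected, and $H^8(BG)$ injects into $H^8(J(\Sigma_5)/G)$. So there is an invariant cycle
\[
Z=\sum c(\alpha^1,\alpha^2,\alpha^3)\;\alpha^1*\alpha^2*\alpha^3
\]
with $\ind Z\neq0$. The sum is over triples of disjoint triangles of $\Sigma_5$.

The equation $\partial Z=0$ says that the coefficients sum to zero when any one of the nine entries $\alpha^i_j$ varies and the others are fixed. Hence $Z$ does not change if each vertex $\alpha^i_j$ is replaced with the formal difference of the vertices $\alpha^i_j$ and $5+i$ in the $j$-th factor of $\Sigma_8$. This substitution turns each term into a join of three disjoint octahedra.
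\end{proof}

\section{Plugged cells and models}\label{models}

The following definition records the properties of a plugged copy of $\Sigma_k$ that will be used.

\begin{definition}\label{model}
Let $K$ be a finite complex of dimension at most $2$. A {\em model} of $\Sigma_k$ in $K$ consists of a subcomplex $K(\alpha)$ for each simplex $\alpha$ of $\Sigma_k$, and a chain map $\phi\colon\widetilde C_*(\Sigma_k)\to\widetilde C_*(K)$ with $\phi(\emptyset)=\emptyset$, such that
\begin{itemize}
\item $\phi(\alpha)$ is a chain in $K(\alpha)$;
\item $K(\alpha)\subset K(\beta)$ when $\alpha\subset\beta$;
\item $K(\alpha)\cap K(\beta)$ is empty when $\alpha$ and $\beta$ are disjoint.
\end{itemize}
\end{definition}

For an octahedron $S$, let $K(S)$ be the union of the $K(\alpha)$ over its triangles. Disjoint octahedra give cycles $\phi S$ in disjoint subcomplexes $K(S)$.

\begin{example}\label{moore}
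Remove from $\Sigma_8$ the interiors of the $7^3$ triangles $\alpha\in[7]^3$. What remains is contractible. Along the boundary of each removed triangle attach the mapping cylinder of a map $\partial\alpha\to S^1$ of degree $3$, and triangulate the result. The complex $K$ obtained in this way is homotopy equivalent to a wedge of $7^3$ copies of $S^1\cup_3D^2$. In particular it is $\Z[1/3]$-acyclic.

Mod $3$, the fundamental chain of each mapping cylinder has boundary $\partial\alpha$. These chains, together with the unchanged simplices, form a model of $\Sigma_8$ in $K$.
\end{example}

\subsection{Models from Artin groups}\label{artin model}

Let $L$ be a finite flag $2$-complex and let $z$ be a non-zero $2$-cycle of $L$. Choose a triangle $\Delta=\{u_1,u_2,u_3\}$ whose coefficient in $z$ is not zero. For $T\subset\{1,2,3\}$, let $L_T$ be the full subcomplex on the vertices outside $\Delta$ which are adjacent to $u_j$ for all $j\notin T$. Write $L'=L_{123}$ for the full subcomplex on all vertices outside $\Delta$. Since $L$ is flag and $2$-dimensional, $L_\emptyset$ is empty.

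Identify $g\in[k]^3$ with the element $u_1^{g_1}u_2^{g_2}u_3^{g_3}$ of $A_L$. Define a complex $K_k$ whose vertices are the group elements
\[
g\cdot x:=gxg^{-1},\qquad g\in[k]^3,\quad x\text{ a vertex of }L'.
\]
Its simplices are the sets $g\cdot\sigma$, where $\sigma$ is a simplex of $L'$. If $u_j$ is not adjacent to $x$, then $A_L$ retracts onto the free group on $u_j$ and $x$. Using these retractions and the abelianization, one sees that
\begin{equation}\label{equal}
g\cdot x=h\cdot y\iff x=y,\ \text{ and $u_j$ is adjacent to $x$ whenever $g_j\neq h_j$.}
\end{equation}

\begin{lemma}\label{has model}
There is a $2$-chain $z'$ in $L'$ such that, for every $k$, the complex $K_k$ contains a model of $\Sigma_k$ with $K(\alpha)=\alpha\cdot L'$ and $\phi(\alpha)=\alpha\cdot z'$ for all triangles $\alpha$.
\end{lemma}

\begin{proof}
For a simplex $\alpha\colon T\to[k]$ set $K(\alpha)=g\cdot L_T$, where $g\in[k]^3$ extends $\alpha$. By (\ref{equal}) the map $L_T\to K_k$, $x\mapsto g\cdot x$, does not depend on the extension. Clearly $K(\alpha)$ increases with $\alpha$.

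Suppose $\alpha$ and $\beta$ are disjoint, with domains $T$ and $T'$, and suppose $g\cdot x=h\cdot x$ is a common vertex of $K(\alpha)$ and $K(\beta)$. Then $x$ is adjacent to $u_j$ for $j\notin T\cap T'$ by definition, and for $j\in T\cap T'$ by (\ref{equal}). This is impossible, since $L_\emptyset$ is empty.

To define $\phi$, consider the operators $\iota_j$ on $\widetilde C_*(L)$ given by $\iota_j(u_j*\sigma)=\sigma$, and $\iota_j\sigma=0$ if $u_j\notin\sigma$. They anticommute with each other and with $\partial$. Let $\pi$ delete all simplices meeting $\Delta$. For a cycle $c$ one has $\partial\pi c=-\pi(\iota_1+\iota_2+\iota_3)c$. Put
\begin{gather*}
z_{123}=\pi z,\qquad z_{23}=-\pi\iota_1z,\qquad z_{13}=\pi\iota_2z,\qquad z_{12}=-\pi\iota_3z,\\
z_1=\pi\iota_3\iota_2z,\qquad z_2=\pi\iota_1\iota_3z,\qquad z_3=\pi\iota_2\iota_1z,\qquad z_\emptyset=\pi\iota_1\iota_2\iota_3z .
\end{gather*}
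Then $z_T$ is a chain in $L_T$, and
\[
\partial z_{123}=z_{23}-z_{13}+z_{12},\qquad \partial z_{ij}=z_j-z_i,\qquad \partial z_i=z_\emptyset .
\]
Up to sign, $z_\emptyset$ is the coefficient of $\Delta$ in $z$, so after rescaling $z$ it is the empty simplex. Now set $\phi(\alpha)=g\cdot z_T$ and $z'=z_{123}$.
\end{proof}

\section{Cones in contractible $5$-manifolds}\label{cones}

Let $K$ be a finite complex of dimension at most $2$, and let $K^+=K\sqcup\{*\}$. Denote by $CK=K\times[0,\infty)/K\times0$ the infinite cone, with apex $0$. Write $|x|$ for the radius of a point, and set $C_RK=\{|x|\leq R\}$. The {\em support} of $x$ is the smallest simplex whose cone contains $x$; the apex has empty support. The next definition is a variant of the proper expanding maps of \cite{BKK}.

\begin{definition}\label{separating}
A proper map $f\colon CK^+\to W$ is {\em separating} if there is $r>0$ such that $f(x)\neq f(y)$ whenever $x,y$ have disjoint supports and $\max(|x|,|y|)\geq r$.
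\end{definition}

For example, consider a map $K\to\R^4$ which sends disjoint simplices to disjoint sets. Send $*$ to $\infty\in S^4$. The cone on the resulting map is a separating map $CK^+\to\R^5$.

\begin{lemma}\label{action}
If $A_L$ acts properly discontinuously on $W$, then for every $k$ there is a separating map $CK_k^+\to W$.
\end{lemma}

\begin{proof}
Identify $*$ with the element $u_1\in A_L$. The vertices of any simplex $\sigma$ of $K_k^+$ commute, and they are linearly independent in the abelianization. So they form a basis of a free abelian subgroup $H_\sigma\subset A_L$.

We claim that $H_\sigma\cap H_\tau=1$ when $\sigma$ and $\tau$ are disjoint. If one of them is $*$, this is visible in the abelianization. Otherwise let $\sigma=g\cdot\sigma_0$, $\tau=h\cdot\tau_0$, and suppose that $gag^{-1}=ha'h^{-1}\neq1$, where $a,a'$ are words in the vertices of $\sigma_0,\tau_0$ respectively. Abelianizing shows that $a=a'$. Choose a vertex $x\in\sigma_0\cap\tau_0$ with non-zero exponent in $a$. Since $g\cdot x\neq h\cdot x$, some $u_j$ is not adjacent to $x$ and has $g_j\neq h_j$. The elements $g^{-1}h$ and $a$ commute. Their images in the free group on $u_j,x$ are non-trivial powers of the two generators. This contradiction proves the claim.

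Let $X$ be the union of the coordinate tori $(S^1)^\sigma$, $\sigma\in K_k^+$. Sending each generator of $\pi_1X$ to the corresponding element of $A_L$ defines a homomorphism. Since $W$ is contractible, there is an equivariant map from the universal cover $\widetilde X$ to $W$. The positive orthants of the flats $\R^\sigma$ through a base point give a map $CK_k^+\to\widetilde X$. Let $f$ be the composite map to $W$.

The map $\R^\sigma\to W$ is $H_\sigma$-equivariant, and therefore proper. Hence $f$ is proper. Let $\sigma,\tau$ be disjoint, and let $Q_\sigma,Q_\tau\subset W$ be the images of the unit cubes. If $aQ_\sigma$ meets $bQ_\tau$, with $a\in H_\sigma$ and $b\in H_\tau$, then $a^{-1}b$ lies in a fixed finite set. By the claim, $a^{-1}b$ determines $(a,b)$. So the pairs of points of $\R^\sigma\times\R^\tau$ with equal images form a bounded set, and $f$ is separating.
\end{proof}

\subsection{The linking class}\label{linking class}

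Fix a separating map $f\colon CK^+\to W$, and $r$ as in definition \ref{separating}. Choose relatively compact open sets $B_0\subset B\subset B_1$ in $W$ such that $f(C_rK)\subset B_0$ and each of these sets contracts to $f(0)$ within the next. Let
\[
O=W\smallsetminus\big(\overline B_1\cup f(C{*})\big).
\]
This set is open, since $f$ is proper. Choose $R>r$ so large that $f(x)\in O$ for all $x\in CK$ with $|x|=R$. We identify the set of such points with $K$.

The class $\omega$ vanishes on $B\times O\subset\Conf_2W$. Indeed, contracting $B$ within $B_1$ reduces the question to $\{f(0)\}\times O$. A $4$-cycle in $O$ bounds a chain in $W$, and the point $f(0)$ can be moved off this chain along the proper ray $f(C{*})$, which misses $O$. Fix a lift
\[
\widetilde\omega\in H^4(\Conf_2W,\,B\times O).
\]

Let $P$ be the union of the cells $\sigma\times C_R\tau$ over all pairs of disjoint simplices of $K$. Let $P_0\subset P$ be the union of the cells $\sigma\times\tau$. Placing the first point at radius $r$ and applying $f$ to both points gives a map
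\[
(P,P_0)\longrightarrow(\Conf_2W,\,B\times O).
\]
Fix a relative cellular cocycle $\lambda$ representing the pullback of $\widetilde\omega$.

For a $2$-chain $s$, and an edge $e$ disjoint from the simplices of $s$, put
\[
\ell(s)(e)=\lambda(e\times C_Rs).
\]
This $1$-cochain depends linearly on $s$. If $s$ is a cycle, then $\ell(s)$ is a cocycle on any subcomplex disjoint from $s$. Its class is, up to sign, the slant product of $\lambda$ with the relative cycle $C_Rs$. Geometrically, it measures the linking number of a loop with the cone on $s$.

\begin{definition}\label{triple}
Let $s_1,s_2,s_3$ be $2$-cycles in pairwise disjoint subcomplexes $K_1,K_2,K_3$ of $K$. Their {\em triple linking number} is
\[
\mu(s_1;s_2,s_3)=\langle\,\ell(s_2)\cup\ell(s_3),\,s_1\rangle\in\F ,
\]
where the cup product is taken in $K_1$.
\end{definition}

Since classes of degree one anticommute,
\begin{equation}\label{antisymmetry}
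\mu(s_1;s_2,s_3)=-\mu(s_1;s_3,s_2).
\end{equation}

\section{Intrinsic triple linking mod $3$}\label{invariant}

The goal of this section is the following result. The data $f,r,R,\lambda$ are as in section \ref{linking class}.

\begin{theorem}\label{intrinsic}
For any model of $\Sigma_8$ in $K$ there are pairwise disjoint octahedra $S_1,S_2,S_3$ such that $\mu(\phi S_1;\phi S_2,\phi S_3)\neq0$.
\end{theorem}

Regard $J=J(K)$ as the space of triples $(x_1,x_2,x_3)\in(C_RK)^3$ with pairwise disjoint supports and $\max|x_i|=R$. Let $F\colon J\to W^3$ be the restriction of $f\times f\times f$. Two of the three image points may collide near the apex, so $F$ need not land in $\Conf_3W$. We first extend lemma \ref{transfer} across these collisions.

\subsection{The class $\theta$}

Consider the open subsets of $W^3$
\[
V_0=\Conf_3W,\qquad V_i=\{y: y_i\in O,\ \text{and } y_j\in B\text{ for }j\neq i\},\quad i=1,2,3,
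\]
and let $V$ be their union. The sets $V_1,V_2,V_3$ are pairwise disjoint, and $G$ acts freely on $V$. If $x\in J$ and $f(x_i)=f(x_j)$ for some $i\neq j$, then $|x_i|,|x_j|<r$, and so the third point has radius $R$. It follows that $F(J)\subset V$.

Next consider the open sets
\begin{gather*}
Y=\{y: y_1\neq y_2,\ y_1\neq y_3\},\\
U_j=\{y:y_1\in B,\ y_j\in O\}\quad(j=2,3),\qquad U=U_2\cup U_3 .
\end{gather*}
Pulling back $\widetilde\omega$ by $y\mapsto(y_1,y_j)$ gives classes $\widetilde\omega_{1j}\in H^4(Y,Y\cap U_j)$. Using excision, define
\[
\theta=\widetilde\omega_{12}\cup\widetilde\omega_{13}\in H^8(Y,Y\cap U)\cong H^8(Y\cup U,U).
\]
Since $V_0\cup V_1\subset Y$ and $V_2\cup V_3\subset U$, this gives a class in $H^8(V)$, also denoted $\theta$. Its restriction to $V_0$ is $\omega_{12}\omega_{13}$.

\begin{lemma}\label{relation}
$t^4=\epsilon\,\tr(F^*\theta)$ in $H^8(J/G)$.
\end{lemma}

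\begin{proof}
By lemma \ref{transfer}, the class $t^4-\epsilon\tr\theta\in H^8(V/G)$ vanishes on $V_0/G$. So it comes from $H^8(V/G,V_0/G)$. Put $J_0=F^{-1}(V_0)$. It suffices to show that
\begin{equation}\label{relative}
F^*\colon H^8(V/G,V_0/G)\longrightarrow H^8(J/G,J_0/G)
\end{equation}
is zero.

Let $J_1\subset J$ be the open set where $|x_2|,|x_3|<r$. Its three $G$-translates are disjoint, and together with $J_0$ they cover $J$. By excision, (\ref{relative}) is the homomorphism induced by
\[
(J_1,J_1\cap J_0)\longrightarrow(V_1,V_1\cap V_0)=O\times(B\times B,\Conf_2B).
\]
This map factors through $K\times(B_0\times B_0,\Conf_2B_0)$.

The manifold $W$ is orientable, so its diagonal has a Thom class of degree $5$. Under the Thom isomorphisms, the homomorphism
\[
H^8\big(O\times(B\times B,\Conf_2B)\big)\longrightarrow H^8\big(K\times(B_0\times B_0,\Conf_2B_0)\big)
\]
becomes $H^3(O\times B)\to H^3(K\times B_0)$. Since $B_0$ contracts in $B$, this factors through $H^3(K)=0$.
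\end{proof}

\begin{lemma}\label{evaluation}
For $s_1,s_2,s_3$ as in definition \ref{triple},
\[
\langle F^*\theta,\,s_1*s_2*s_3\rangle=\pm\mu(s_1;s_2,s_3).
\]
\end{lemma}

\begin{proof}
Divide $K_1*K_2*K_3\subset J$ into the parts $N_+=\{|x_1|\geq r\}$ and $N_-=\{|x_1|\leq r\}$. Then $F(N_+)\subset Y$ and $F(N_-)\subset U$. So the left hand side is the value of $\widetilde\omega_{12}\cup\widetilde\omega_{13}$ on the part of the cycle in $N_+$, taken relative to $N_+\cap N_-$.

Shrink the radius of $x_1$ to $r$, keeping $x_2$ and $x_3$ fixed. This deforms $F|_{N_+}$ within $Y$, and it is stationary on $N_+\cap N_-$. The final map factors through the projection
\[
(N_+,N_+\cap N_-)\longrightarrow K_1\times(C_RK_2,K_2)\times(C_RK_3,K_3)
\]
which forgets the radius of $x_1$. The projection carries our relative cycle to $\pm s_1\times C_Rs_2\times C_Rs_3$.

On the target, $\widetilde\omega_{1j}$ is the pullback of the class of $\lambda$ from $K_1\times(C_RK_j,K_j)$. Only its K\"unneth component in $H^1(K_1)\otimes H^3(C_RK_j,K_j)$ pairs non-trivially with $C_Rs_j$, and the result of this pairing is $\pm\ell(s_j)$. The formula follows.
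\end{proof}

\begin{proof}[Proof of theorem \ref{intrinsic}]
By the last condition in definition \ref{model}, $\phi^{\otimes3}$ restricts to a chain map $\widetilde C_*(J(\Sigma_8))\to\widetilde C_*(J)$. It is equivariant and preserves the augmentation. Let $Z'$ be the image of the cycle $Z$ of lemma \ref{cycle}. By lemma \ref{relation},
\[
\epsilon\,\langle F^*\theta,Z'\rangle=\ind Z'=\ind Z\neq0 .
\]
The cycle $Z'$ is a linear combination of cycles $\phi S_1*\phi S_2*\phi S_3$, with the $S_i$ pairwise disjoint. So $F^*\theta$ is non-zero on one of them, and lemma \ref{evaluation} applies.
\end{proof}

\section{Applications: proofs of theorems \ref{main} and \ref{embedding}}\label{proofs}

In both proofs we contradict theorem \ref{intrinsic} by showing that the plugs do not contribute to $\mu$. We begin with the simpler case.

\begin{proof}[Proof of theorem \ref{embedding}]
Let $K$ be the complex of example \ref{moore}. A map $K\to\R^4$ sending disjoint simplices to disjoint sets would give a separating map $CK^+\to\R^5$. By theorem \ref{intrinsic}, some subcomplex $K(S)$ would then carry two classes of degree one with non-zero product.

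However, the boundary of each triangle of $S$ is null-homologous mod $3$ in $K(S)$, and these boundaries generate the first homology of the $1$-skeleton $S^{(1)}$. So every class in $H^1(K(S))$ is pulled back from $K(S)/S^{(1)}$. This quotient is a wedge of $2$-spheres and copies of $S^1\cup_3D^2$. The group $H^1$ of each summand has dimension at most one, and squares of classes of degree one vanish mod $3$. Hence all such products are zero.
\end{proof}

For theorem \ref{main} we use the product Ramsey theorem \cite[\S5.1]{GRS} in the following form. Given a number of colors, there is $k$ such that for any coloring of $\binom{[k]}2^3$ one can find $I_1,I_2,I_3\subset[k]$, each with $8$ elements, for which $\binom{I_1}2\times\binom{I_2}2\times\binom{I_3}2$ is monochromatic.

\begin{proof}[Proof of theorem \ref{main}]
The inequality $\actdim A_L\leq6$ is known \cite{BKK, ADOS}. Suppose $\actdim A_L\leq5$. Passing to the interior and multiplying by a Euclidean space if necessary, we get a properly discontinuous action on a contractible $5$-manifold $W$ without boundary.

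Choose $L'$ and $z'$ as in section \ref{artin model} and lemma \ref{has model}. The set $C^1(L')$ of cochains is finite. Take $k$ as in the product Ramsey theorem for $|C^1(L')|^8$ colors, and put $K=K_k$. Lemma \ref{action} gives a separating map $CK^+\to W$. Define the cochains $\ell(s)$ as in section \ref{linking class}.

For disjoint triangles $\alpha,\beta\in[k]^3$, let
\[
w(\alpha,\beta)\in C^1(L')
\]
be the restriction of $\ell(\phi\beta)$ to $K(\alpha)=\alpha\cdot L'\cong L'$. Given a two-element subset of $[k]$ in each of the three coordinates, there are $8$ ways to distribute their elements between $\alpha$ and $\beta$. They are indexed by the sign vector
\[
\eta=(\eta_1,\eta_2,\eta_3),\qquad \eta_j=\sgn(\beta_j-\alpha_j).
\]
Color the triple of subsets by the $8$ corresponding values of $w$. We obtain a copy $I_1*I_2*I_3$ of $\Sigma_8$ on which $w(\alpha,\beta)=w_\eta$ depends only on $\eta$. From now on all triangles and octahedra lie in this copy.

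Let $S=(b_1-b_1')*(b_2-b_2')*(b_3-b_3')$ be an octahedron disjoint from $\alpha$. Summing over its eight triangles gives
\begin{equation}\label{rank one}
\ell(\phi S)|_{K(\alpha)}=n(\alpha,S)\,w_0,
\end{equation}
where
\[
w_0=\sum_\eta\eta_1\eta_2\eta_3\,w_\eta,\qquad
n(\alpha,S)=\prod_{j=1}^3\frac{\sgn(b_j-\alpha_j)-\sgn(b_j'-\alpha_j)}2 .
\]
Indeed, if $b_j$ and $b_j'$ lie on the same side of $\alpha_j$ for some $j$, the terms cancel in pairs. Otherwise each $\eta$ occurs exactly once, with coefficient $n(\alpha,S)\,\eta_1\eta_2\eta_3$. The point of (\ref{rank one}) is that the cochain $w_0$ depends on neither $\alpha$ nor $S$.

Order the vertices of $L'$. This orders the vertices of each simplex of $K$, compatibly with all of the isomorphisms $K(\alpha)\cong L'$. Compute cup products of cochains by the Alexander--Whitney formula. Let $S_1,S_2,S_3$ be pairwise disjoint octahedra, and write $S_1=\sum c_\alpha\alpha$. Since $\phi(\alpha)=\alpha\cdot z'$, equation (\ref{rank one}) gives
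\[
\mu(\phi S_1;\phi S_2,\phi S_3)=\langle w_0\cup w_0,z'\rangle\sum_\alpha c_\alpha\,n(\alpha,S_2)\,n(\alpha,S_3).
\]
The right hand side is symmetric in $S_2$ and $S_3$. By (\ref{antisymmetry}) the left hand side is antisymmetric. Since $2\neq0$ in $\F$, both sides vanish. This holds for all triples of disjoint octahedra, contradicting theorem \ref{intrinsic} for the restriction of the model to $I_1*I_2*I_3$.
\end{proof}

\begin{proof}[Proof of corollary \ref{gap}]
The group $A_L\times F_2$ is the Artin group of the suspension $L*S^0$. This is a $3$-dimensional flag complex with $H_3(L*S^0;\Z/2)=H_2(L;\Z/2)=0$. By statement (b) in the introduction, $\actdim(A_L\times F_2)\leq7$.

It is shown in \cite{BKK} that $\obdim\leq\actdim$, that $\obdim F_2=\actdim F_2=2$, and that $\obdim(\Gamma\times\Gamma')\geq\obdim\Gamma+\obdim\Gamma'$. Therefore $\obdim A_L\leq5$. Both strict inequalities now follow from theorem \ref{main}.
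\end{proof}

{\bf Remark.} The argument is special to the prime $3$. For $p$ points in $W$, the analogue of lemma \ref{transfer} is a relation in degree $4(p-1)$. The $p$-fold deleted join of a $2$-complex has dimension $3p-1$, which is smaller when $p\geq5$. Theorem \ref{main} and statement (a) together determine $\actdim A_L$ for every flag $2$-complex except those for which $H^2(L;\Z)$ is finite of order prime to $6$. We do not treat these complexes. It is natural to ask whether Milnor invariants of length $p$ give an obstruction for the Moore space $S^1\cup_pD^2$ when $p\geq5$.

\begin{thebibliography}{99}

\bibitem{AKS} E. Alkin, Yu. Khromin and A. Skopenkov, {\em Linking invariants of spatial graphs}, arXiv:2608.15860.

\bibitem{AK} G. Arone and V. Krushkal, {\em Embedding obstructions in $\R^d$ from the Goodwillie--Weiss calculus and Whitney disks}, arXiv:2101.10995.

\bibitem{ADOS} G. Avramidi, M. Davis, B. Okun and K. Schreve, {\em The action dimension of right-angled Artin groups}, Bull. Lond. Math. Soc. 48 (2016), 115--126.

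\bibitem{AN} G. Avramidi and T. T. Nguyen Phan, {\em Fungible obstructions to embedding $2$-complexes}, arXiv:2105.10984.

\bibitem{AOS} G. Avramidi, B. Okun and K. Schreve, {\em Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021), 711--723.

\bibitem{BKK} M. Bestvina, M. Kapovich and B. Kleiner, {\em Van Kampen's embedding obstruction for discrete groups}, Invent. Math. 150 (2002), 219--235.

\bibitem{BLVZ} A. Bj\"orner, L. Lov\'asz, S. Vre\'cica and R. \v Zivaljevi\'c, {\em Chessboard complexes and matching complexes}, J. London Math. Soc. 49 (1994), 25--39.

\bibitem{CKSS} J. S. Carter, S. Kamada, M. Saito and S. Satoh, {\em A theorem of Sanderson on link bordisms in dimension $4$}, Algebr. Geom. Topol. 1 (2001), 299--310.

\bibitem{CL} F. Cohen and E. Lusk, {\em Configuration-like spaces and the Borsuk--Ulam theorem}, Proc. Amer. Math. Soc. 56 (1976), 313--317.

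\bibitem{DLS} M. Davis, G. Le and K. Schreve, {\em Action dimensions of some simple complexes of groups}, J. Topol. 12 (2019), 1266--1314.

\bibitem{FKT} M. Freedman, V. Krushkal and P. Teichner, {\em Van Kampen's embedding obstruction is incomplete for $2$-complexes in $\R^4$}, Math. Res. Lett. 1 (1994), 167--176.

\bibitem{GPPTW} X. Goaoc, P. Pat\'ak, Z. Pat\'akov\'a, M. Tancer and U. Wagner, {\em Bounding Helly numbers via Betti numbers}, in: A Journey Through Discrete Mathematics, Springer, 2017.

\bibitem{GRS} R. Graham, B. Rothschild and J. Spencer, {\em Ramsey theory}, second edition, Wiley, 1990.

\bibitem{KK} S. Kim and T. Koberda, {\em Embedability between right-angled Artin groups}, Geom. Topol. 17 (2013), 493--530.

\bibitem{Kr} M. Kranjc, {\em Embedding $2$-complexes in $\R^4$}, Pacific J. Math. 133 (1988), 301--313.

\bibitem{K} V. Krushkal, {\em Link groups of $4$-manifolds}, arXiv:math/0510507.

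\bibitem{M} J. Milnor, {\em Link groups}, Ann. of Math. 59 (1954), 177--195.

\end{thebibliography}

\end{document}
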